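# Diffusive relaxation of the solid-on-solid and Discrete Gaussian surfaces in the rough phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Glauber dynamics of the two-dimensional solid-on-solid and Discrete Gaussian models at high temperature has relaxation time of order exactly $L^2$, and mixes from a flat surface in time $O(L^2\log L)$. The proof starts from the Gaussian smoothing step of Bauerschmidt, Park and Rodriguez. We show that, under renormalisation, the smoothed model becomes convex uniformly over all field configurations.

## 1. Introduction

Let $\Lambda=\{1,\dots,L\}^2$ with $L\ge3$. For $\sigma\in\mathbb Z^\Lambda$ put
$$H(\sigma)=\sum_{xy}V(\sigma_x-\sigma_y),\qquad V(k)=\beta|k|^p,\qquad \mu\propto e^{-H},$$
where the sum is over nearest-neighbour edges and $1\le p\le2$. The case $p=1$ is the solid-on-solid (SOS) model, and $p=2$ is the Discrete Gaussian model. We consider two kinds of boundary condition.

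* *Unpinned:* periodic or free. Then $\mu$ is a measure on configurations modulo constants.
* *Pinned:* arbitrary integer heights are fixed outside $\Lambda$, and the edges leaving $\Lambda$ are included in $H$.

The Glauber dynamics resamples each height from its conditional law at rate one. Write $\operatorname{Var}_x$ and $\operatorname{Ent}_x$ for variance and entropy conditional on the heights off $x$, and set
$$\mathcal E(F)=\sum_x\mu(\operatorname{Var}_xF),\qquad \mathcal D(F)=\sum_x\mu(\operatorname{Ent}_xF).$$
The relaxation time $t_{\rm rel}$, the inverse spectral gap, is the best constant in $\operatorname{Var}_\mu F\le t_{\rm rel}\,\mathcal E(F)$. Let $t_{\rm mix}(\sigma)$ be the first time at which the law of the dynamics started from $\sigma$ is within $1/4$ of $\mu$ in total variation.

### Previous results

For small $\beta$ both models are rough, by Fröhlich and Spencer [FS]. Bauerschmidt, Park and Rodriguez [BPR] proved that the Discrete Gaussian model then scales to the Gaussian free field. A recent preprint [O] extends this to the whole rough phase.

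A rough surface is conjectured to have relaxation time of order $L^2$ and mixing time of order $L^2\log L$. See Chui and Weeks [CW] for the diffusive prediction, and [AT, §1.3] for the conjecture and its status. The closest results are the following.

* Diffusive bounds, up to logarithms, hold for the one-dimensional SOS interface [CMT], following [MS].
* Sharp results hold for the real-valued lattice free field [GG].
* The exactly solvable lozenge tiling model has mixing time $L^{2+o(1)}$ in various domains [CMT, LT, AT].
* Bauerschmidt and Bodineau [BB1] proved $t_{\rm rel}\asymp L^2$ for the *hierarchical* Discrete Gaussian model. They identify convexity at large fields as the main obstacle to going beyond hierarchical models.

Work on two-dimensional SOS dynamics, such as [CLMST], concerns low temperature. The log-Sobolev inequalities of [BB2, R] concern the ultraviolet limit of the massive sine-Gordon model. To my knowledge, not even a polynomial upper bound on $t_{\rm rel}$ was known for either of our models in the rough phase.

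### New results

There is an absolute constant $\beta_0>0$ such that the following hold for $0<\beta\le\beta_0$ and all $L\ge3$. Constants $c,C$ are absolute, while $c',C'$ may depend on $\beta$ and $p$.

**Theorem A (Discrete Gaussian model).** Let $p=2$, with any unpinned or pinned boundary condition. Then for all bounded $F\ge0$,
$$\operatorname{Ent}_\mu F\le CL^2\,\mathcal D(F).$$
Moreover $c'L^2\le t_{\rm rel}\le CL^2$, and $t_{\rm mix}(\sigma)\le C'L^2\log(L+H(\sigma))$ for every $\sigma$.

**Theorem B (SOS model and all $1\le p\le2$).** With periodic or free boundary conditions,
$$c'L^2\le t_{\rm rel}\le C'L^2 .$$
Moreover $t_{\rm mix}(\sigma)\le C'L^2\log L$ whenever $\operatorname{osc}\sigma:=\max\sigma-\min\sigma\le\log L$.

The upper bounds in Theorem B use the recently proved Kannan–Lovász–Simonovits inequality [BKL]. With Klartag's earlier bound [K] in its place, they hold with one more factor $\log L$. Theorem A uses neither result. We do not reach the roughening temperature, and we do not treat pinned boundaries for $p<2$.

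### The method

The key idea of [BPR] is that one i.i.d. Gaussian step turns the integer constraint into a smooth periodic potential, whose oscillating part then contracts under renormalisation. We use a variant that makes sense for non-quadratic $V$: we add i.i.d. Gaussian noise to the heights.

Dynamics requires estimates that hold for *every* value of the smoothed field, so we replace the polymer expansion by a convexity argument. At each scale we split the effective Hamiltonian into a convex part and a part that oscillates under constant shifts. In two dimensions, one period of the shift has the same small Euclidean length $\delta$ on a block at every scale. A third-cumulant estimate then contracts the oscillating part by a factor $C\delta$ per scale. The FKG inequality keeps the correlation length under control.

The passage from covariance bounds to functional inequalities follows [BB2, CE]. The use of FKG to bound a covariance matrix by its row sums appears in [BD].

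### Tools

For $\pi\propto e^{-U}$ write $\mathcal I_\pi(G)=\pi(|\nabla G|^2/G)$. We use the FKG inequality, tensorisation, the Holley–Stroock bounded perturbation lemma (see [BGL]), and the following results.

* **Bakry–Émery.** If $\nabla^2U\ge m>0$, then $\operatorname{Ent}_\pi G\le\mathcal I_\pi(G)/(2m)$.
* **Cramér–Rao and Brascamp–Lieb.** If $U$ is uniformly convex, then $\pi(\nabla^2U)^{-1}\le\operatorname{Cov}_\pi\le\pi((\nabla^2U)^{-1})$.
* **HWI** (Otto–Villani; [V, Cor. 20.13]). On a flat cylinder, if $\nabla^2U\ge-r$ and the probability measures $\pi$ and $G\pi$ have second moments, then $\operatorname{Ent}_\pi G\le W\sqrt{\mathcal I_\pi(G)}+rW^2/2$. Here $W$ is their quadratic Wasserstein distance.
* **KLS** [BKL, Thm 1.1]. If $\pi$ is log-concave on $\mathbb R^n$, then $\operatorname{Var}_\pi G\le C\|\operatorname{Cov}_\pi\|\,\pi(|\nabla G|^2)$.
* **Ricard–Xu** [RX]. For $1<s\le2$, on any probability space, $(\mathbb E\phi)^2+(s-1)\|\phi-\mathbb E\phi\|_s^2\le\|\phi\|_s^2$.

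## 2. The smoothed model

From now on, either the model is unpinned, or it is pinned and $p=2$.

Let $d$ be the graph distance. Let $d_x$ be the distance from $x$ to $\mathbb Z^2\setminus\Lambda$ in the pinned case, and $d_x=\infty$ otherwise. Define $A$ by $(v,Av)=\sum_{xy}(v_x-v_y)^2$, summing over the edges of $H$, with $v=0$ off $\Lambda$. Then $0\le A\le8$, and the smallest nonzero eigenvalue of $A$ has order $L^{-2}$. We write $|\cdot|$ for the Euclidean norm and $\mathbf 1$ for the constant vector. Matrix inequalities are in the sense of quadratic forms unless stated otherwise. Bounds on Hessians hold at every point.

The second differences of $V$ lie in $[0,b]$, where $b=2\beta$. Write
$$b=\varepsilon\delta^2,\qquad \ell_j=8^j,\qquad \delta_j=\delta/\ell_j .$$
We first fix a small absolute constant $\varepsilon$, and then take $\delta$ small enough. This determines $\beta_0$. In Sections 2–4 the constants $c,C$ do not depend on $\varepsilon$ or $\delta$.

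For $\eta\in\mathbb R^\Lambda$ let
$$f_j(\eta)=\log\sum_{\sigma\in\mathbb Z^\Lambda}\exp\Big(-H(\sigma)-\tfrac12|\delta_j\sigma|^2+(\eta,\delta_j\sigma)\Big).$$
Let $\mu_{j,\eta}$ be the probability measure on $\mathbb Z^\Lambda$ with these weights, and put
$$P_j(\eta)=\nabla^2f_j(\eta)=\delta_j^2\operatorname{Cov}_{\mu_{j,\eta}}(\sigma).$$
Since $V$ is convex, $\mu_{j,\eta}$ satisfies the FKG lattice condition. Hence **$P_j$ has nonnegative entries**.

Call a law $\lambda$ on $\mathbb Z$ *confined* if $\lambda(k)\propto e^{-\delta^2k^2/2-W(k)}$ with $W$ convex. All one-site conditional laws of $\mu_{0,\eta}$ are confined.

**Lemma 1.** A confined law with mode $k_0$ has variance at most $v_*:=(1+10^{-5})\delta^{-2}$, and $\lambda(e^{\delta^2(k-k_0)^2/4})\le C$.

*Proof.* For $i\ge0$ we have $\lambda(k_0\pm(i+1))/\lambda(k_0\pm i)\le e^{-\delta^2i}$. By comparison of likelihood ratios on each side of $k_0$, the variable $|k-k_0|$ is stochastically dominated by $Y$, where $\mathbb P(Y=i)\propto e^{-\delta^2i(i-1)/2}$ for $i\ge1$. Riemann sums give $\mathbb E(\delta Y)^2\to1$ and $\mathbb Ee^{(\delta Y)^2/4}\to\sqrt2$ as $\delta\to0$. ∎

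**Lemma 2.** For every $x$,
$$\sum_yP_0(x,y)e^{d(x,y)}\le1+10^{-4},\qquad \sum_{y\ne x}P_0(x,y)e^{d(x,y)}\le C\varepsilon .$$
If $p=2$, then also $P_0(x,x)\ge c$, and $P_0(x,y)\ge c\varepsilon$ for neighbours $x\sim y$.

*Proof.* This is Dobrushin's argument. Let $m_x$ be the conditional mean of $\sigma_x$ given the other heights. Raising a neighbour by one multiplies the conditional weights by $e^{\chi(\sigma_x)}$, where $\chi$ has increments in $[0,b]$. The intermediate tilts by $e^{s\chi}$, $0\le s\le1$, are confined. Along them the mean has derivative $\operatorname{Cov}(\sigma_x,\chi)\in[0,\gamma]$, where $\gamma=bv_*\le2\varepsilon$.

Thus $\gamma\sum_{z\sim x}\sigma_z-m_x$ is increasing, and FKG gives
$$\operatorname{Cov}(\sigma_x,\sigma_y)=1_{x=y}\,\mathbb E\operatorname{Var}_x\sigma_x+\operatorname{Cov}(m_x,\sigma_y)\le v_*1_{x=y}+\gamma\sum_{z\sim x}\operatorname{Cov}(\sigma_z,\sigma_y).$$
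Iterating, $P_0\le\delta^2v_*\sum_{n\ge0}(\gamma\,\mathrm{Adj})^n$ entrywise, where $\mathrm{Adj}$ is the adjacency matrix. The row sums of $\mathrm{Adj}^n$ weighted by $e^{d(x,y)}$ are at most $(4e)^n$. This proves the upper bounds.

If $p=2$, the increments of $\chi$ equal $b$. The laws above are discrete Gaussians with atoms at most $C\delta$, so their variances are at least $c\delta^{-2}$. Hence $P_0(x,x)\ge c$, and $m_x-c\varepsilon\sigma_y$ is increasing for $y\sim x$. FKG gives $P_0(x,y)\ge c\varepsilon P_0(y,y)$. ∎

The next lemma is an unbounded-spin version of a result of Caputo, Menz and Tetali [CMeT].

**Lemma 3.** For $\rho=\mu_{0,\eta}$ and bounded $F\ge0$, we have $\operatorname{Ent}_\rho F\le2\sum_x\rho(\operatorname{Ent}_xF)$.

*Proof.* In this proof $E_x$ and $E_{xy}$ average the indicated heights under $\rho$, conditionally on the rest. Put
$$\mathcal D_x(F)=\operatorname{Ent}F-\operatorname{Ent}E_xF,\qquad \mathcal D_{xy}(F)=\operatorname{Ent}F-\operatorname{Ent}E_{xy}F,\qquad \mathcal D_\rho=\sum_x\mathcal D_x .$$
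We claim that for $x\neq y$,
$$\mathcal D_{xy}\le\big(1+\tfrac1{16}1_{x\sim y}\big)(\mathcal D_x+\mathcal D_y).\tag{1}$$
For non-neighbours this is tensorisation.

For neighbours, let $\omega(k,l)$ be the conditional law of the two heights. Let $(k_0,l_0)$ be a mode and $\omega_1,\omega_2$ the marginals. Then
$$\omega(k,l)\propto\lambda_1(k)\lambda_2(l)e^{u(k,l)},\qquad |u(k,l)|\le\varepsilon\delta^2|k-k_0||l-l_0|,$$
where $\lambda_1=\omega(\cdot\,|\,l_0)$ and $\lambda_2=\omega(\cdot\,|\,k_0)$ are confined with modes $k_0,l_0$. By Lemma 1, for each finite $r$ we have $e^{|u|}\to1$ in $L^r(\lambda_1\otimes\lambda_2)$ as $\varepsilon\to0$, uniformly in all other data. By Jensen's inequality the same holds for $(\omega_i/\lambda_i)^{\pm1}$. Hölder's inequality therefore gives, for small $\varepsilon$,
$$\Big\|\frac{\omega}{\omega_1\otimes\omega_2}-1\Big\|_{L^{18}(\omega_1\otimes\omega_2)}\le\frac1{17}.$$
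Let $s=18/17$. For functions $\phi_1(k),\phi_2(l)$ with means $\bar\phi_i$, the Hölder, Cauchy–Schwarz and Ricard–Xu inequalities give
$$\omega(\phi_1\phi_2)\le\bar\phi_1\bar\phi_2+(s-1)\|\phi_1-\bar\phi_1\|_s\|\phi_2-\bar\phi_2\|_s\le\|\phi_1\|_s\|\phi_2\|_s .$$
Suppose $\omega(F)=1$, let $F_1,F_2$ be the marginal densities, and take $\phi_i=F_i^{1/s}$. The variational formula for entropy gives $\operatorname{Ent}F_1+\operatorname{Ent}F_2\le s\operatorname{Ent}F$. Since $2-s=16/17$, this proves (1).

Next, $\operatorname{Ent}E_yE_xF\ge\operatorname{Ent}E_{xy}F$, so $\mathcal D_y(E_xF)\le\mathcal D_{xy}(F)-\mathcal D_x(F)$. Also $\mathcal D_x(E_xF)=0$. Summing with (1), and writing $n=|\Lambda|$,
$$\sum_x\mathcal D_\rho(E_xF)\le\big(n-\tfrac12\big)\mathcal D_\rho(F).$$
Let $F^{(i)}=E_{x_i}\cdots E_{x_1}F$, with independent uniform sites $x_1,x_2,\dots$. Then $\mathbb E\mathcal D_\rho(F^{(i)})\le(1-\frac1{2n})^i\mathcal D_\rho(F)$, so
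$$\operatorname{Ent}F-\mathbb E\operatorname{Ent}F^{(m)}=\frac1n\sum_{i<m}\mathbb E\mathcal D_\rho(F^{(i)})\le2\mathcal D_\rho(F).$$
The $F^{(m)}$ are uniformly bounded, and $\mathcal D_\rho(F^{(m)})\to0$ almost surely. Hence every pointwise limit point is constant, and $\mathbb E\operatorname{Ent}F^{(m)}\to0$. ∎

## 3. One renormalisation step

For a symmetric matrix $K$ and $\varphi\in\mathbb R^\Lambda$, let
$$K^\varphi(x,y)=K(x,y)\cosh(\varphi_x-\varphi_y).$$
This is the symmetric part of $e^\varphi Ke^{-\varphi}$, where $e^{\varphi}$ acts by multiplication. The following is the weighted Helffer–Sjöstrand estimate [HS].

**Lemma 4.** Let $\pi\propto e^{-U}$, with $U$ smooth, uniformly convex and of bounded Hessian. Suppose $(\nabla^2U)^\varphi\ge m>0$. For smooth $F,G$ with gradients of at most linear growth,
$$|\operatorname{Cov}_\pi(F,G)|\le m^{-1}\|e^{\varphi}\nabla F\|_{L^2(\pi)}\|e^{-\varphi}\nabla G\|_{L^2(\pi)}.$$

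*Proof.* Let $Z_s$ be the stationary diffusion with generator $\Delta-\nabla U\cdot\nabla$. Its Jacobian in the starting point solves $\dot Y_s=-\nabla^2U(Z_s)Y_s$, $Y_0=I$. The semigroup formula for the covariance reads
$$\operatorname{Cov}_\pi(F,G)=\int_0^\infty\mathbb E\big(Y_s\nabla F(Z_0),\nabla G(Z_s)\big)\,ds .$$
Differentiating $|e^\varphi Y_sv|^2$ gives $|e^\varphi Y_sv|\le e^{-ms}|e^\varphi v|$. Now apply Cauchy–Schwarz. ∎

Let $q=63/64$, and let $\xi$ be a standard Gaussian vector. Define
$$\mathcal Rf(\eta)=\log\mathbb E\,e^{f(\eta/8+\sqrt q\,\xi)} .$$
Gaussian integration shows that $f_{j+1}=\mathcal Rf_j$. Let $\pi_{f,\eta}\propto e^{-U}$ with $U(z)=|z-\eta/8|^2/(2q)-f(z)$. Then
$$\nabla^2U=q^{-1}-\nabla^2f,\qquad \nabla^2\mathcal Rf(\eta)=\frac{\operatorname{Cov}_{\pi_{f,\eta}}(z)-q}{64q^2}.\tag{2}$$

**Lemma 5.** Let $f$ be smooth with bounded Hessian.

1. Let $0\le s<1/64$. If $\nabla^2f$ and $(\nabla^2f)^\varphi$ are both at most $(1-s)^{-1}$, then $(\nabla^2\mathcal Rf)^\varphi\le(1-64s)^{-1}$.
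2. Let $S,S'\ge0$ be constant matrices. If $(I+S)^{-1}\le\nabla^2f\le(I+S')^{-1}$, then $(I+64S)^{-1}\le\nabla^2\mathcal Rf\le(I+64S')^{-1}$.

*Proof.* We use (2) and the identity
$$\frac{(q^{-1}-(1+S)^{-1})^{-1}-q}{64q^2}=(1+64S)^{-1}.$$
For the first part take $S=-s$, and apply Lemma 4 to $F=(e^{-\varphi}v,z)$ and $G=(e^\varphi v,z)$. For the second, apply the Cramér–Rao and Brascamp–Lieb bounds. ∎

For symmetric $K$ we will use the identity
$$(v,Kv)=\sum_x(K\mathbf 1)_xv_x^2-\tfrac12\sum_{x,y}K(x,y)(v_x-v_y)^2.\tag{3}$$

**Lemma 6.** Let $\ell\ge1$. Suppose $|K(x,y)|\le ae^{-d(x,y)/\ell}$ for $x\ne y$, and $|(K\mathbf 1)_x|\le ae^{-d_x/\ell}$. Then $\pm K\le Ca\ell^6A$.

*Proof.* In (3), bound $(v_x-v_y)^2$ by $d(x,y)$ times the sum of squared gradients along a shortest path. In the pinned case, bound $v_x^2$ in the same way using a shortest path to the boundary. An edge lies on at most $Cr^4$ of the chosen paths of length $r$. Finally, $\sum_rr^5e^{-r/\ell}\le C\ell^6$. ∎

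## 4. Convexity at all scales

### Definitions

Let $\mathcal B_j$ be the partition of $\{1,\dots,L\}^2$ by the grid of squares of side $\ell_j$, with the last row and column truncated. A block has at most $\ell_j^2$ sites and diameter at most $2\ell_j$. At most $C(1+r)^2$ blocks lie within distance $r\ell_j$ of a given block. The dimension enters through the bound
$$|\delta_j1_B|\le\delta\qquad(B\in\mathcal B_j).\tag{4}$$
With indicator functions acting as projections, define
$$\|\psi\|_j=\sup_\eta\max_{B,B'\in\mathcal B_j}e^{d(B,B')/(4\ell_j)}\,\|1_B\nabla^2\psi(\eta)1_{B'}\|_{\rm op},\qquad \mathsf M_j\psi(\eta)=\int_0^1\psi(\eta+s\delta_j\mathbf 1)\,ds .$$

Starting from $\psi_0=f_0-\frac12|\cdot|^2$, define recursively
$$w_j=\psi_j-\mathsf M_j\psi_j,\qquad g_j=f_j-w_j,\qquad \psi_{j+1}=f_{j+1}-\mathcal Rg_j .$$
Thus $w_j$ is the oscillating part of $f_j$, and
$$\nabla^2g_0=\mathsf M_0P_0,\qquad g_{j+1}=\mathcal Rg_j+\mathsf M_{j+1}\psi_{j+1}.\tag{5}$$

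To measure the correlation length, set for $0\le u\le1$
$$\Phi_j(u)=\sup\big\{\lambda_{\max}\big(P_j(\eta)^{\sqrt u\,\varphi}\big):\ \eta\in\mathbb R^\Lambda,\ \varphi\text{ is }\ell_j^{-1}\text{-Lipschitz}\big\}.$$
The matrix entries here are nonnegative, nondecreasing, convex functions of $u$. The top eigenvalue of a symmetric matrix with nonnegative entries is a supremum over nonnegative unit vectors. Hence **$\Phi_j$ is nondecreasing and convex**.

The pinned case needs one more quantity. Put $k[g]=\mathbf 1-(\nabla^2g)\mathbf 1$ and
$$N_j(k)=\sup_\eta\max_{B\in\mathcal B_j}e^{d_B/(16\ell_j)}|1_Bk(\eta)|,\qquad d_B=\min_{x\in B}d_x .$$
In that case $H$ equals $\frac b2(\sigma,A\sigma)$ plus an affine function. Substituting $\sigma\mapsto\sigma+\mathbf 1$ gives
$$\nabla f_j(\eta+\delta_j\mathbf 1+b\delta_j^{-1}A\mathbf 1)=\nabla f_j(\eta)+\delta_j\mathbf 1 .$$
Since $\delta_j\mathsf M_jP_j\mathbf 1=\nabla f_j(\cdot+\delta_j\mathbf 1)-\nabla f_j$, it follows that
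$$\mathsf M_jk[f_j](\eta)=\varepsilon\ell_j^2\int_0^1P_j(\eta+\delta_j\mathbf 1+sb\delta_j^{-1}A\mathbf 1)\,A\mathbf 1\,ds .\tag{6}$$
The vector $A\mathbf 1$ is nonnegative, bounded by $4$, and supported on $\{d_x=1\}$.

Finally, let $D_j=\frac18-2^{-j-4}$ and $Q_j(t)=(I+t\ell_j^2A)^{-1}$.

### The induction

**Proposition 7.** There are constants $C_0$ and $\kappa=c\varepsilon\in(0,\frac12]$ such that, for small $\delta$ and all $j\ge0$, the functions above are well defined and the following hold.

* **(a)** $\|\psi_j\|_j\le C_0(C_0\delta)^j$.
* **(b)** $\Phi_j(u)\le(1-D_ju)^{-1}$ for $2^{-j}\le u\le1$.
* **(c)** In the unpinned case, $g_j-\frac12|\cdot|^2=\mathsf M_j(f_j-\frac12|\cdot|^2)$.
* **(d)** If $p=2$, then $Q_j(1-2^{-j-1})\le\nabla^2g_j\le Q_j(\kappa+\kappa2^{-j})$.
* **(e)** In the pinned case, $N_j(k[g_j])\le C_0^{j+1}$.

We first record what (a)–(e) imply at a given scale.

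In the unpinned case, $f_j(\eta)-\frac12|\eta|^2=\log\sum_\sigma e^{-H(\sigma)-|\eta-\delta_j\sigma|^2/2}$ has period $\delta_j\mathbf 1$. So by (c), $g_j-\frac12|\cdot|^2$ is invariant under all constant shifts. Therefore $\nabla^2g_j=\mathsf M_jP_j$ is a symmetric matrix with nonnegative entries and row sums one. Together with (d), this gives in every case
$$\nabla^2g_j\le I.\tag{7}$$
For $j\ge1$ and $\ell_{j+1}^{-1}$-Lipschitz $\varphi$, statement (a) and Schur's test over blocks give
$$\|e^\varphi\nabla^2w_je^{-\varphi}\|_{\rm op}\le r_j:=(C_1\delta)^j,\tag{8}$$
with $C_1$ absolute. Put $r_0=10^{-4}$, and take $\delta$ so small that $r_j\le10^{-4}4^{-j}$ for all $j$. By (7) and (8), or by Lemma 2 when $j=0$,
$$P_j\le1+r_j.\tag{9}$$

*Proof of Proposition 7.*

**Scale zero.** Lemma 2 gives (a) and (b), and (c) holds by definition. In the pinned case, (6) and Lemma 2 give
$$c\varepsilon(A\mathbf 1)_x\le k[g_0]_x\le C\varepsilon e^{-d_x},$$
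which proves (e). In the unpinned case $k[g_0]=A\mathbf 1=0$.

For $p=2$, apply (3), Lemma 2 and Lemma 6 to $I-\mathsf M_0P_0$. This gives $c\varepsilon A\le I-\nabla^2g_0\le C\varepsilon A$. Take $2\kappa=c\varepsilon$, and require $C\varepsilon\le1/10$. Since $(I+A/2)^{-1}\le I-A/10$ and $I-2\kappa A\le(I+2\kappa A)^{-1}$, statement (d) follows.

Now assume (a)–(e) at scale $j$. By (7), $\mathcal Rg_j$ is well defined.

**Step 1: the correlation length.** Let $2^{-j-7}\le u\le2^{-j}$. Interpolate between (9) at $u=0$ and (b) at $u=2^{-j}$, using convexity:
$$\Phi_j(u)\le1+r_j+\frac{uD_j}{1-2^{-j}D_j}\le1+u\Big(2^{j+7}r_j+D_j+\frac{2^{-j}}{56}\Big)\le1+D_{j+1}u .$$
The last step uses $0.0128+\frac1{56}<\frac1{32}$. Together with (b), this gives
$$\Phi_j(u)\le(1-D_{j+1}u)^{-1}\qquad(2^{-j-7}\le u\le1).\tag{10}$$
Since $\sqrt u/\ell_{j+1}=\sqrt{u/64}/\ell_j$, Lemma 5(1) yields (b) at scale $j+1$.

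For $0\le\theta\le1$ let $f^\theta=g_j+\theta w_j$, and let $\varphi$ be $\ell_{j+1}^{-1}$-Lipschitz. Then
$$(\nabla^2f^\theta)^\varphi\le\Phi_j(1/64)+r_j\le1+\tfrac1{511}+10^{-4}.$$
For $j\ge1$ the first inequality follows from (8). For $j=0$ it holds because $\nabla^2f^\theta$ is an average of values of $P_0$. Since $q^{-1}=1+\frac1{63}$, we conclude:

$(\ast)$ *Lemma 4 applies to every $\pi_{f^\theta,\eta}$, with $m=1/100$, for every $\ell_{j+1}^{-1}$-Lipschitz $\varphi$.*

**Step 2: contraction.** Write $\ell=\ell_{j+1}$, and fix $\pi=\pi_{f^\theta,\eta}$. Say that a smooth function $X$ is *localised at $B$* if $|e^{d(\cdot,B)/\ell}\nabla X|\le1$ everywhere.

Suppose $X_1,X_2,X_3$ are localised at sets $B_1,B_2,B_3$ of diameter at most $2\ell$, and put $d_{ik}=d(B_i,B_k)$. We claim that their third cumulant under $\pi$ satisfies
$$|\langle X_1;X_2;X_3\rangle|\le Ce^{-(d_{12}+d_{13})/(4\ell)}.\tag{11}$$
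Centre the $X_i$. By $(\ast)$ with $\varphi=0$, each has $L^2$ norm at most $10$. For $\varphi=d(\cdot,B_1)/\ell$ we have $|e^{-\varphi}\nabla X_i|\le e^{-d_{1i}/\ell}$. So $(\ast)$ gives
$$|\langle X_1;X_2;X_3\rangle|=|\operatorname{Cov}(X_1,X_2X_3)|\le C(e^{-d_{12}/\ell}+e^{-d_{13}/\ell}).$$
The cumulant is symmetric, so we may let the index outside a closest pair play the role of $1$. This gives the bound $Ce^{-d_*/\ell}$, where $d_*$ is the median of the three distances. Each distance is at most $2d_*+2\ell$, which proves (11).

Taylor's formula gives $w_j=\sum_{B\in\mathcal B_j}w_B$, where
$$w_B(z)=-\int_0^1(1-s)\big(\delta_j1_B,\nabla\psi_j(z+s\delta_j\mathbf 1)\big)\,ds .$$
The gradient of $w_B$ is an integral of the vectors $\nabla^2\psi_j\,\delta_j1_B$. Summing over blocks and using (4),
$$|e^{d(\cdot,B)/\ell}\nabla w_B|\le C\delta\|\psi_j\|_j .$$

Now $\psi_{j+1}=\mathcal Rf^1-\mathcal Rf^0$. Let $v_1,v_2$ be unit vectors supported in $B_1,B_2\in\mathcal B_{j+1}$. Differentiating (2) in $\theta$ gives
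$$(v_1,\nabla^2\psi_{j+1}(\eta)v_2)=\frac1{64q^2}\int_0^1\sum_{B\in\mathcal B_j}\big\langle(v_1,z);(v_2,z);w_B\big\rangle_{\pi_{f^\theta,\eta}}\,d\theta .$$
Apply (11) and sum $e^{-d(B_1,B)/(4\ell)}$ over $B$. We obtain
$$\|\psi_{j+1}\|_{j+1}\le C\delta\,\|\psi_j\|_j ,$$
with $C$ independent of $C_0$. This proves (a).

**Step 3: the unpinned case.** Completing the square gives
$$\mathcal R\big(\tfrac12|\cdot|^2+h\big)(\eta)=\tfrac12|\eta|^2+\log\mathbb Ee^{h(8\eta+\sqrt{63}\,\xi)}+\text{const}.$$
Thus $\mathcal Rg_j-\frac12|\cdot|^2$ is invariant under constant shifts, and so is fixed by $\mathsf M_{j+1}$. Statement (c) follows from (5).

**Step 4: the pinned boundary.** Put $K=\mathsf M_{j+1}\nabla^2\psi_{j+1}$. By (5),
$$K\mathbf 1=\mathsf M_{j+1}\big(k[\mathcal Rg_j]-k[f_{j+1}]\big),\qquad k[g_{j+1}]=k[\mathcal Rg_j]-K\mathbf 1.\tag{12}$$
In the unpinned case $K\mathbf 1=0$, by Step 3. In the pinned case we bound the two terms.

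First, (b) at $u=1$, with $\varphi=d(\cdot,y)/\ell$, gives $P_{j+1}(x,y)\le3e^{-d(x,y)/\ell}$. So (6) gives
$$N_{j+1}(\mathsf M_{j+1}k[f_{j+1}])\le C\ell^5 .$$

Second, let $\Theta(z)=(\mathbf 1,z-\nabla g_j(z))$, so that $\nabla\Theta=k[g_j]$. Under $\pi=\pi_{g_j,\eta}\propto e^{-U}$, integration by parts gives $\operatorname{Cov}_\pi(z,(\mathbf 1,\nabla U))=\mathbf 1$. Also $(\mathbf 1,\nabla U)=\Theta+(\mathbf 1,z)/(64q)+\text{const}$. With (2), these give
$$k[\mathcal Rg_j](\eta)=q^{-1}\operatorname{Cov}_\pi(z,\Theta).$$
For $B'\in\mathcal B_{j+1}$, apply $(\ast)$ with $\varphi=d(\cdot,B')/\ell$:
$$|1_{B'}k[\mathcal Rg_j]|\le CN_j(k[g_j])\sum_{B\in\mathcal B_j}e^{-d(B,B')/(8\ell_j)-d_B/(16\ell_j)}\le CN_j(k[g_j])\,e^{-d_{B'}/(16\ell_j)} .$$

By (12), both $N_{j+1}(K\mathbf 1)$ and $N_{j+1}(k[g_{j+1}])$ are at most $CN_j(k[g_j])+C\ell^5\le C_0^{j+2}$, if $C_0$ is large. This proves (e).

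**Step 5: the stiffness for $p=2$.** By (a) at scale $j+1$,
$$|K(x,y)|\le(C\delta)^{j+1}e^{-d(x,y)/(4\ell)},\qquad |(K\mathbf 1)_x|\le(C\delta)^{j+1}.$$
Here and below, fixed powers of $\ell=8^{j+1}$ are absorbed into $C^{j+1}$. Step 4 also gives $|(K\mathbf 1)_x|\le C^{j+1}e^{-d_x/(16\ell)}$. Take the geometric mean of the two bounds on $K\mathbf 1$, and apply Lemma 6 with length $32\ell$. This yields
$$\pm K\le(C\sqrt\delta)^{j+1}A.\tag{13}$$
By Lemma 5(2),
$$Q_{j+1}(1-2^{-j-1})\le\nabla^2\mathcal Rg_j\le Q_{j+1}(\kappa+\kappa2^{-j}).$$
For $0\le t'\le t\le1$ we have $Q_{j+1}(t')-Q_{j+1}(t)\ge(t-t')A/(81\ell^2)$. For small $\delta$, the coefficient in (13) is at most $\kappa2^{-j-2}/(81\ell^2)$ for every $j$. Since $\nabla^2g_{j+1}=\nabla^2\mathcal Rg_j+K$, statement (d) follows. ∎

## 5. From convexity to the dynamics

Let $\sigma\sim\mu$, and let $\xi_0,\xi_1,\dots$ be independent standard Gaussian vectors. Set
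$$\eta_0=\delta\sigma+\xi_0,\qquad \eta_{j+1}=\eta_j/8+\sqrt q\,\xi_{j+1}.$$
Then $\eta_j-\delta_j\sigma$ is a standard Gaussian vector independent of $\sigma$. Bayes' formula shows that:

* $\eta_j$ has law $\nu_j\propto e^{f_j(\eta)-|\eta|^2/2}d\eta$;
* given $\eta_j$, the law of $\sigma$ is $\mu_{j,\eta_j}$;
* given $\eta_{j+1}$, the law of $\eta_j$ is $\pi_{f_j,\eta_{j+1}}$.

In the unpinned case, all variables are taken modulo the simultaneous shift $\sigma\mapsto\sigma+\mathbf 1$, $\eta_j\mapsto\eta_j+\delta_j\mathbf 1$. The conditional laws are as stated once a representative of the conditioning variable is chosen. The measure $\nu_j$ then lives on the cylinder $\mathbb R^\Lambda/\mathbb Z\delta_j\mathbf 1$.

Let $J\ge1$ be minimal with $\ell_J\ge L$, and write $\nu=\nu_J$.

**Lemma 8.** For bounded $F\ge0$, let $G(\eta)=\mu_{J,\eta}(F)$ and $a=\mathbb E\operatorname{Ent}(F\,|\,\eta_J)$. Then
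$$\operatorname{Ent}_\mu F=a+\operatorname{Ent}_\nu G,\qquad \mathcal I_\nu(G)\le4a,\qquad a\le CL^2\mathcal D(F).$$
Likewise, for bounded real $F$ and $\tilde a=\mathbb E\operatorname{Var}(F\,|\,\eta_J)$,
$$\operatorname{Var}_\mu F=\tilde a+\operatorname{Var}_\nu G,\qquad \nu(|\nabla G|^2)\le2\tilde a,\qquad \tilde a\le CL^2\mathcal E(F).$$

*Proof.* Put $G_j(\eta)=\mu_{j,\eta}(F)$ and $a_j=\mathbb E\operatorname{Ent}(F\,|\,\eta_j)$. For a unit vector $v$, let $X$ be $(v,\delta_j\sigma)$ centred under $\mu_{j,\eta}$. Since (9) holds at every point, $\log\mu_{j,\eta}(e^{sX})\le(1+r_j)s^2/2$. The entropy inequality gives
$$s\,(v,\nabla G_j)=s\,\mu_{j,\eta}(FX)\le\operatorname{Ent}_{\mu_{j,\eta}}F+\tfrac12(1+r_j)s^2G_j .$$
Optimising over $s$ and $v$,
$$|\nabla G_j|^2/G_j\le2(1+r_j)\operatorname{Ent}_{\mu_{j,\eta}}F .$$
In particular $\mathcal I_\nu(G)\le4a$. The chain rule for entropy, and Bakry–Émery for $\pi_{f_j,\eta_{j+1}}$, now give
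$$a_{j+1}=a_j+\mathbb E\operatorname{Ent}(G_j(\eta_j)\,|\,\eta_{j+1})\le a_j+\frac{1+r_j}{q^{-1}-1-r_j}\,a_j=\frac{64\,a_j}{1-63r_j}.$$
The $r_j$ are summable, so $a_J\le C\ell_J^2a_0\le CL^2a_0$. Lemma 3 gives $a_0\le2\mathcal D(F)$, because further conditioning decreases mean conditional entropy.

The variance statements follow by applying this to $1+sF$ and letting $s\to0$. ∎

**The last scale in the unpinned case.** By (c), the function $s\mapsto w_J(\eta+s\delta_J\mathbf 1)$ has period one and mean zero. It is therefore bounded by the supremum of its second derivative. By (8), $|w_J|\le r_J\delta_J^2L^2\le1$. With (c) and (7) we obtain:

$(\ast\ast)$ *The density of $\nu$ is within a factor $e^2$ of that of $\bar\nu\propto e^{g_J-|\eta|^2/2}d\eta$. The measure $\bar\nu$ is the product of the uniform measure on a circle of length $\delta_JL\le1$ and a log-concave measure on $\mathbf 1^\perp$.*

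We also need an equilibrium estimate. It is the complex translation bound of McBryan and Spencer [McS], in dual form.

**Lemma 9.** In the unpinned case:

1. $\mu((v,\sigma)^2)\le C'L^2|v|^2$ for $v\perp\mathbf 1$;
2. $\mu((\sigma_x-\sigma_y)^2)\le C'$ for $x\sim y$;
3. $\mu((\operatorname{osc}\sigma)^2)\le C'\log^2L$.

*Proof.* The function $\hat w(\alpha)=\sum_ke^{-V(k)+ik\alpha}$ is periodic and analytic in a strip. It is strictly positive on $\mathbb R$, being a multiple of a periodised symmetric $p$-stable density. Taylor expansion of $\log\hat w$ gives
$$|\hat w(\alpha-is)|\le\hat w(\alpha)e^{C's^2}\qquad(\alpha\in\mathbb R,\ |s|\le c'),$$
because the linear term is purely imaginary.

Orient the edge set $E$, and let $\mathrm d\sigma\in\mathbb Z^E$ be the gradient of $\sigma$. The gradients form a subgroup $\Gamma\subset\mathbb Z^E$. Let $\Gamma^\perp\subset(\mathbb R/2\pi\mathbb Z)^E$ be its annihilator, with Haar probability measure. For $\|\zeta\|_\infty\le c'$, orthogonality of characters gives
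$$\sum_{n\in\Gamma}\prod_{e\in E}e^{-V(n_e)+\zeta_en_e}=\int_{\Gamma^\perp}\prod_{e\in E}\hat w(\alpha_e-i\zeta_e)\,d\alpha .$$
Hence $\mu(e^{(\zeta,\mathrm d\sigma)})\le e^{C'|\zeta|^2}$ for such $\zeta$. By scaling, $\mu((\zeta,\mathrm d\sigma)^2)\le C'|\zeta|^2$ for all $\zeta$. Taking $\zeta=\mathrm dA^{-1}v$ proves the first claim, and taking the indicator of an edge proves the second.

For the third, take $\zeta$ to be $c'$ times the unit current flow between two sites $x,y$. This flow is bounded by one and has energy at most $C\log L$. So $\mu(e^{c'(\sigma_x-\sigma_y)})\le L^{C'}$. Summing over $x,y$ gives $\mu(e^{c'\operatorname{osc}\sigma})\le L^{C'+4}$, which implies the claim. ∎

## 6. Proofs of the theorems

Let $F_s$ be the density, relative to $\mu$, of the dynamics at time $s$ started from $\sigma$. Let $h(s)=\operatorname{Ent}_\mu F_s$. We use two standard facts:
$$-h'(s)=\sum_x\mu\big(\operatorname{Cov}_x(F_s,\log F_s)\big)\ge\mathcal D(F_s),\qquad h(0)=\log\frac1{\mu(\sigma)}\le H(\sigma)+C'L^2.\tag{14}$$
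The first inequality is Jensen's. For the second, bound the partition function by keeping only the edges of a spanning tree, with the boundary wired in the pinned case.

### Upper bounds in Theorem A

By (d), $I-\nabla^2g_J\ge I-Q_J(\kappa)\ge c$ on $(\ker A)^\perp$.

In the pinned case, the potential of $\nu$ has Hessian $I-P_J\ge c-r_J\ge c/2$, for small $\delta$. So Bakry–Émery applies to $\nu$. In the unpinned case, apply Bakry–Émery to the log-concave factor in $(\ast\ast)$, tensorise with the log-Sobolev inequality of the circle, and use Holley–Stroock.

In both cases $\operatorname{Ent}_\nu G\le C\mathcal I_\nu(G)$. Lemma 8 then gives $\operatorname{Ent}_\mu F\le CL^2\mathcal D(F)$. Linearising gives $t_{\rm rel}\le CL^2$. By (14), $h(s)\le e^{-s/(CL^2)}h(0)$, and Pinsker's inequality gives the bound on $t_{\rm mix}(\sigma)$.

### Upper bound on the relaxation time in Theorem B

For a unit vector $v\perp\mathbf 1$, Lemma 9 gives
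$$\nu((v,\eta)^2)=1+\delta_J^2\,\mu((v,\sigma)^2)\le C'.$$
So the log-concave factor in $(\ast\ast)$ has covariance at most $C'$. By KLS, tensorisation and Holley–Stroock, $\operatorname{Var}_\nu G\le C'\nu(|\nabla G|^2)$. Lemma 8 gives $t_{\rm rel}\le C'L^2$.

### Mixing time in Theorem B

Run one copy of the dynamics from $\sigma$, where $\operatorname{osc}\sigma\le\log L$. Run another from $\sigma'\sim\mu$, choosing the representative that agrees with $\sigma$ at one fixed site. Use the same clocks and the same quantile updates.

This coupling preserves order and commutes with integer shifts. Hence the supremum distance between the copies never exceeds $\operatorname{osc}\sigma+\operatorname{osc}\sigma'$.

Apply Lemma 8 to $F=F_s$. The measures $G\nu$ and $\nu$ are obtained from the two copies by multiplying by $\delta_J$ and adding standard Gaussian noise. Using the same noise for both, their Wasserstein distance satisfies
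$$W^2\le\delta_J^2L^2\,\mathbb E(\operatorname{osc}\sigma+\operatorname{osc}\sigma')^2\le C'\log^2L .$$
By (9), the potential of $\nu$ has Hessian at least $-r_J$. Also $r_J\log^2L\le C$. The HWI inequality and Lemma 8 give
$$h\le a+C'\sqrt a\,\log L+C',\qquad a\le CL^2\mathcal D(F_s).$$
By (14), as long as $h$ exceeds a sufficiently large constant,
$$-h'\ge c'L^{-2}\min\{h,\ h^2/\log^2L\}.$$
Since $h(0)\le C'L^3$, integration shows that $h(s_0)\le R:=C'\log L$ at some time $s_0\le C'L^2\log L$.

The part of $F_{s_0}$ on $\{F_{s_0}>e^{8(R+1)}\}$ has mass at most $1/8$, because $\mu(F_{s_0}\log_+F_{s_0})\le R+1$. The remaining part has $L^2(\mu)$ norm at most $e^{4(R+1)}$. So the total variation distance at time $s_0+s$ is at most
$$\tfrac18+e^{4(R+1)-s/t_{\rm rel}} .$$
This is at most $1/4$ for some $s\le C'L^2\log L$.

### Lower bounds on the relaxation time

We test with $F=(v,\sigma)$, where $v\perp\ker A$. For every $j$,
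$$\operatorname{Var}_\mu F\ge\mathbb E\operatorname{Var}(F\,|\,\eta_j)=\delta_j^{-2}\,\mathbb E(v,P_j(\eta_j)v),\qquad \mathcal E(F)\le C'|v|^2.\tag{15}$$
In the unpinned case the second bound follows from Lemma 9(2). In the pinned case, the one-site conditional laws are discrete Gaussians of fixed width, so their variances are bounded.

*Pinned case.* Let $v$ be the lowest eigenvector of $A$. By (d) and (8),
$$(v,P_Jv)\ge(v,Q_J(1)v)-r_J|v|^2\ge c|v|^2 .$$
So (15) gives $t_{\rm rel}\ge c'L^2$.

*Unpinned case.* Since always $t_{\rm rel}\ge|\Lambda|^{-1}$, we may assume $L\ge160$. Choose $j\ge1$ with $L/160<\ell_j\le L/20$. Let $v_x=\cos(2\pi x_1/L)$, so that $|v|^2=L^2/2$.

The function $\varphi=Lv/(2\pi\ell_j)$ is $\ell_j^{-1}$-Lipschitz. The matrix $\bar P=\nabla^2g_j=\mathsf M_jP_j$ is stochastic, and (b) gives
$$\tfrac12\sum_{x,y}\bar P(x,y)(\varphi_x-\varphi_y)^2\le(\mathbf 1,\bar P^\varphi\mathbf 1)\le2L^2 .$$
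By (3), $(v,(I-\bar P)v)\le8\pi^2\ell_j^2$. With (8),
$$(v,P_jv)\ge(1-r_j)L^2/2-8\pi^2\ell_j^2\ge L^2/4 .$$
So (15) again gives $t_{\rm rel}\ge c'L^2$. This completes the proofs of Theorems A and B. ∎

## References

[AT] A. Aggarwal, F. Toninelli, *Mixing times for Glauber dynamics of lozenge tilings of the hexagon*, arXiv:2605.26664.

[BB1] R. Bauerschmidt, T. Bodineau, *Spectral gap critical exponent for Glauber dynamics of hierarchical spin models*, Comm. Math. Phys. 373 (2020).

[BB2] R. Bauerschmidt, T. Bodineau, *Log-Sobolev inequality for the continuum sine-Gordon model*, Comm. Pure Appl. Math. 74 (2021).

[BD] R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for near critical Ising models*, Comm. Pure Appl. Math. 77 (2024).

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BKL] P. Bizeul, B. Klartag, J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474. The proof builds on a criterion of Song and Zhang. See also K. Balasubramanian, S. Kasiviswanathan, arXiv:2610.07728.

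[BPR] R. Bauerschmidt, J. Park, P.-F. Rodriguez, *The Discrete Gaussian model, I. Renormalisation group flow at high temperature*, Ann. Probab. 52 (2024).

[CE] Y. Chen, R. Eldan, *Localization schemes: a framework for proving mixing bounds for Markov chains*, FOCS 2022.

[CLMST] P. Caputo, E. Lubetzky, F. Martinelli, A. Sly, F. Toninelli, *Dynamics of (2+1)-dimensional SOS surfaces above a wall: slow mixing induced by entropic repulsion*, Ann. Probab. 42 (2014).

[CMeT] P. Caputo, G. Menz, P. Tetali, *Approximate tensorization of entropy at high temperature*, Ann. Fac. Sci. Toulouse 24 (2015).

[CMT] P. Caputo, F. Martinelli, F. Toninelli, *Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach*, Comm. Math. Phys. 311 (2012).

[CW] S. T. Chui, J. D. Weeks, *Dynamics of the roughening transition*, Phys. Rev. Lett. 40 (1978).

[FS] J. Fröhlich, T. Spencer, *The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas*, Comm. Math. Phys. 81 (1981).

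[GG] S. Ganguly, R. Gheissari, *Cutoff for the Glauber dynamics of the lattice free field*, Probab. Math. Phys. 4 (2023).

[HS] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).

[K] B. Klartag, *Logarithmic bounds for isoperimetry and slices of convex sets*, Ars Inveniendi Analytica (2023).

[LT] B. Laslier, F. Toninelli, *Lozenge tilings, Glauber dynamics and macroscopic shape*, Comm. Math. Phys. 338 (2015).

[McS] O. McBryan, T. Spencer, *On the decay of correlations in SO(n)-symmetric ferromagnets*, Comm. Math. Phys. 53 (1977).

[MS] F. Martinelli, A. Sinclair, *Mixing time for the solid-on-solid model*, Ann. Appl. Probab. 22 (2012).

[O] OpenAI, *BKT universality for height and planar spin fields*, preprint (2026), github.com/openai/math.

[R] A. F. Radu, *Log-Sobolev inequality for the sine-Gordon model in the subcritical regime*, arXiv:2611.01403.

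[RX] É. Ricard, Q. Xu, *A noncommutative martingale convexity inequality*, Ann. Probab. 44 (2016).

[V] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
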